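\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\mZ{{\mathbb Z}}
\def\mQ{{\mathbb Q}}
\def\mC{{\mathbb C}}
\def\mF{{\mathbb F}}
\def\mP{{\mathbb P}}
\def\CA{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\CD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\CL{{\mathcal L}}
\def\CO{{\mathcal O}}
\def\Fil{{\rm Fil}}
\def\gr{{\rm gr}}
\def\Sym{{\rm Sym}}
\def\ra{\rightarrow}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the heights of $F$-isocrystals on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth projective curve of genus $g$ with $s$ marked points over a perfect field of characteristic $p>0$, and let $\CE$ be a logarithmic $F$-isocrystal of rank $r$ on $C$. Every lattice in $\CE$ has a height, which generalises the degree of the Hodge line bundle of an abelian scheme. We show that these heights are non-negative and that the least of them satisfies the Arakelov inequality
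$$
h(\CE)\leq\frac{r^3-r}{12}\,\max(2g-2+s,0).
$$
The bound involves neither $p$ nor the slopes, and no lifting of the Hodge filtration is assumed. The constant is sharp for every $r$. For irreducible $\CE$, we also find a lattice of least height whose Hodge numbers have no gaps, and we prove a Northcott property. As an application, we bound the number of jumps of the Newton polygon linearly in $2g-2+s$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth, projective and geometrically connected curve of genus $g$ over a perfect field $k$. Let $D\subseteq C$ be a reduced divisor of degree $s$ and put
$$
\chi:=\max(2g-2+s,0).
$$
Let $\pi:\CA\ra C$ be a semiabelian scheme, which is abelian outside $D$. Its height $h(\CA)$ is the degree of its Hodge line bundle $\omega$. Suppose for a moment that $D$ is empty and that $\CL$ is a symmetric, rigidified and relatively ample line bundle on $\CA$, with $\pi_*\CL$ of rank $d$. In the sharp form due to Maillot and R\"ossler \cite{MR}, the key formula reads $\det(\pi_*\CL)^{\otimes 24}\simeq\omega^{\otimes(-12d)}$. It thus expresses the height in terms of theta functions, and this is Moret-Bailly's route in \cite{MB} to the positivity and finiteness properties of $h(\CA)$. In characteristic $0$, the height has a third basic property (see \cite{Faltings} and \cite{Deligne}):

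\begin{theor}[Faltings, Deligne]\label{FD}
If $k$ has characteristic $0$ then $h(\CA)\leq\frac12\dim(\CA/C)\cdot\chi$.
\end{theor}

For cohomology of higher weight, $h(\CA)$ is replaced by the Griffiths height $\sum_i\deg(\Fil^i)$, where $\Fil^\bullet$ is the Hodge filtration. Over $\mC$, Peters \cite{Peters} and Jost and Zuo \cite{JZ} bound the degrees of the Hodge bundles by multiples of $\chi$. The Griffiths height is the model for Kato's height of a motive \cite{Kato-heights}.

Suppose from now on that $k$ has characteristic $p>0$. No bound of this kind can then hold. Indeed, the Frobenius twist $\CA^{(p)}$ has height $p\cdot h(\CA)$, and Moret-Bailly \cite{MB-P1} constructs abelian surfaces of height $p-1$ over $\mP^1$, with good reduction everywhere. Both examples are produced by isogenies of $p$-power degree. So the quantity that one may hope to bound is the least height in an isogeny class.

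This quantity makes sense in any weight. The role of the isogeny class is played by an $F$-isocrystal $(\CE,\Phi)$ on $C$ with logarithmic poles along $D$. The crystalline cohomology of a semistable family, in any degree, is an example. The members of the class are the lattices $M\subseteq\CE$. If $\Phi(F^*M)\subseteq M$, the height of $M$ is
$$
h(M):=\frac1p\deg\big(M/\Phi(F^*M)\big)
$$
(see section 2 for the definitions). For the Dieudonn\'e crystal of $\CA$ this number is $h(\CA)$, and for a family satisfying the hypotheses of Mazur and Ogus it is the Griffiths height. Let us introduce the invariant
$$
h(\CE):=\inf_M h(M)
$$
and call a lattice {\it minimal} if it realises the infimum. We allow $\CE$ to carry an action of a finite extension $E$ of $\mQ_p$. The rank of $\CE$ is then of the form $r\cdot[E:\mQ_p]$, and we say that $\CE$ has rank $r$ over $E$.

Our main result is the following.

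\begin{theor}\label{main}
Let $\CE$ be an $F$-isocrystal of rank $r$ over $E$ on $(C,D)$.
\begin{itemize}
\item[\rm (a)] There is a minimal lattice in $\CE$ which is stable under $\CO_E$, and
$$
0\ \leq\ h(\CE)\ \leq\ [E:\mQ_p]\cdot\frac{r^3-r}{12}\cdot\chi.
$$
\item[\rm (b)] For every $r\geq 1$, every $p\geq r$ and every $E$, there exist $C$, $D$ and $\CE$ over $\overline{\mF}_p$, with $\chi>0$, for which the upper bound is attained.
\end{itemize}
\end{theor}

Thus an Arakelov inequality holds in characteristic $p$ in all ranks and all weights, with a constant which does not depend on $p$. For $r=2$ this constant is the one in Theorem \ref{FD}.

In the next two statements we take $E=\mQ_p$. The {\it Hodge slopes} $\mu_1\leq\dots\leq\mu_r$ of a lattice $M$ are the exponents of the elementary divisors of $\Phi(F^*M)$ relative to $M$ at the generic point of $C$.

\begin{theor}\label{irr}
Let $\CE$ be an irreducible $F$-isocrystal of rank $r$ on $(C,D)$.
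\begin{itemize}
\item[\rm (a)] There is a minimal lattice in $\CE$ such that $\mu_{j+1}-\mu_j\leq 1$ for $1\leq j<r$.
\item[\rm (b)] Suppose that $k$ is finite and let $c>0$. Up to multiplication by powers of $p$, there are only finitely many lattices $M\subseteq\CE$ such that $h(M)\leq c$ and $\mu_1\geq -c$.
\end{itemize}
\end{theor}

Theorems \ref{main} (a) and \ref{irr} (a) have the following consequence, in which lattices no longer appear.

\begin{cor}\label{jumps}
Suppose that $k$ is algebraically closed. Let $\CE$ be an $F$-isocrystal of rank $r$ on $(C,D)$ and let $n:=2^rr^4$. The Newton polygon of $\CE$ is constant outside a subset of $C(k)$ with at most $\frac{r^3-r}{6}\,p^{n}\chi$ elements.
\end{cor}

We have not tried to optimise $n$. Notice that a modular curve has $(p-1)\chi/2$ supersingular points, so here the bound has to grow linearly in $\chi$ and has to depend on $p$.

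The earlier Arakelov inequalities in characteristic $p$ that we know of require a hypothesis on the Kodaira-Spencer map, on the Hodge bundle or on liftability. Szpiro's inequality for families of curves \cite{Szpiro} contains the degree of inseparability of the family. For abelian varieties, see Esnault and Viehweg \cite{EV}; see also Yuan \cite{Yuan}, who uses inseparable isogenies to make the Hodge bundle positive. In higher weight, the semistability theorems of Lan, Sheng and Zuo \cite{LSZ} apply to crystals whose Hodge filtration lifts to the Witt vectors and is short compared to $p$. The positivity of the Griffiths bundle in characteristic $p$ is discussed by Goldring \cite{Goldring}. Combined with Mazur's inequality, Theorem \ref{irr} (a) gives a lower bound for the Newton polygons of $\CE$ of the type proved by V.~Lafforgue \cite{Lafforgue} and by Drinfeld and Kedlaya \cite{DK}; it shows that this bound comes from an integral structure. Over finite fields, the jumps of the Newton polygon were bounded by Tsuzuki \cite{Tsuzuki} and Kedlaya \cite{Kedlaya} by means of $L$-functions. Corollary \ref{jumps} does not involve the ground field, and for $\chi=0$ it contains Tsuzuki's constancy theorem on elliptic curves.

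The scope of Theorem \ref{main} has one important limit. We do not show that a minimal lattice is the cohomology of a variety, nor that it has the Hodge numbers of the family one started from. In particular, the theorem does not assert a bound independent of $p$ for the height of some abelian variety isogenous to $\CA$.

The proof of Theorem \ref{main} (a) rests on the fact that a lattice is minimal if and only if its reduction modulo $p$ is semistable as a bundle with connection. The height is defined by the Frobenius, but this criterion involves the connection alone. Langton's algorithm therefore produces a minimal lattice, and Griffiths transversality bounds its height. The proof of Theorem \ref{main} (b) uses modular curves.

The text is organised as follows. In section 2, we define the height and we prove the versions of Griffiths transversality and of Langton's theorem that we need. The statements above are proved in section 3.

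{\bf Notation and conventions.} We write $W$ for the ring of Witt vectors of $k$, $F$ for the absolute Frobenius of $C$ and $\eta$ for the generic point of $C$. We put $\Omega:=\Omega_{C/k}(\log D)$. A subbundle is a subsheaf with locally free quotient. A subsheaf of a module with connection is horizontal if the connection preserves it. We denote by $\varpi$ a uniformiser of $E$, by $e$ its ramification index and by $f$ its residue degree.

\section{Preliminaries}

\subsection{Lattices and their heights}

Fix a smooth projective curve $\CC$ over $W$ lifting $C$, and a divisor $\CD\subseteq\CC$, \'etale over $W$, lifting $D$. A {\it crystal} is a coherent sheaf on $\CC$ with a connection, which has logarithmic poles along $\CD$ and is quasi-nilpotent modulo every power of $p$. By \cite[Th. 6.2]{Kato-log} and Grothendieck's existence theorem, these are the coherent crystals on the logarithmic crystalline site of $(C,D)$ over $W$. The choice of $(\CC,\CD)$ is thus immaterial, and there is a pull-back functor $F^*$ on crystals.

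Locally on the $p$-adic completion of $\CC$, this functor is the pull-back by a lifting of $F$ of the form $t\mapsto t^p$, where $t$ is an \'etale coordinate which defines $\CD$ near the points of $D$. In particular $F^*$ is exact. On crystals killed by $p$, it is the usual Frobenius pull-back.

An {\it $F$-isocrystal} on $(C,D)$ is the generic fibre $\CE$ of a locally free crystal, together with a horizontal isomorphism $\Phi:F^*\CE\ra\CE$. It is irreducible if it has no horizontal subbundle stable under $\Phi$, other than $0$ and $\CE$. A {\it lattice} in $\CE$ is a vector bundle $M$ on $\CC$ which extends $\CE$ and is preserved by the connection. Every lattice is a crystal, and
$$
\varphi(M):=\Phi(F^*M)
$$
is again a lattice. Since $\CC$ is regular of dimension $2$, its reflexive sheaves are locally free. Hence the intersection of two lattices is a lattice, and an inclusion between lattices may be checked at $\eta$.

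If $T$ is a coherent sheaf on $\CC$ killed by a power of $p$, we put
$$
\deg(T):=\sum_{i\geq 0}\deg(p^iT/p^{i+1}T).
$$
The terms on the right are degrees of coherent sheaves on $C$, torsion included. By d\'evissage, $\deg$ is additive in exact sequences; it is the degree of the determinant considered in \cite{BS}. If $T$ is a crystal then $\deg(F^*T)=p\deg(T)$. For two lattices $M,M'$, we choose a lattice $M''$ contained in both and we define
$$
[M:M']:=\deg(M/M'')-\deg(M'/M'').
$$
This integer does not depend on $M''$ and it is additive in chains of lattices. The {\it height} of $M$ is
$$
h(M):=\tfrac1p\,[M:\varphi(M)].
$$

\begin{lemma}\label{basic}
\begin{itemize}
\item[\rm (a)] The quotient of $\CE$ by a horizontal subbundle has degree $0$. In particular $[M:pM]=\deg(M/pM)=0$ for every lattice $M$.
\item[\rm (b)] For any two lattices $M,M'$, we have $h(M')=h(M)+\frac{p-1}{p}\,[M:M']$.
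\end{itemize}
\end{lemma}

\begin{proof}
(a) At a point of $\CD$, the residue of $F^*\CE$ is $p$ times the Frobenius conjugate of the residue of $\CE$. Since $F^*\CE\simeq\CE$, the set of valuations of the non-zero eigenvalues of the residue is stable under $v\mapsto v+1$. So the residues of $\CE$ are nilpotent, and so are those of any quotient. In characteristic $0$, the degree of a bundle with logarithmic connection is minus the sum of the traces of its residues.

(b) We have $[\varphi(M):\varphi(M')]=p\,[M:M']$, and thus
$$
[M':\varphi(M')]=-[M:M']+[M:\varphi(M)]+p\,[M:M'].\qedhere
$$
\end{proof}

By (a), heights do not change when $\Phi$ is multiplied by a power of $p$.

Here is the geometric meaning of these notions; it is not used in the proofs of the general statements. Let $u:X\ra C$ be a projective semistable family, smooth outside $D$. Its relative logarithmic crystalline cohomology in degree $n$ defines an $F$-isocrystal (see \cite[Par. 2]{HK}), and the bidual of the integral cohomology is a lattice $M$ in it. Suppose that the crystalline and the Hodge cohomology sheaves are locally free and that the Hodge spectral sequence degenerates. The theorem of Mazur and Ogus (see \cite{Ogus}) then identifies the filtration of the next subsection with the Hodge filtration, and gives
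$$
h(M)=\sum_a a\cdot\deg R^{n-a}u_*\Omega^a_{X/C}(\log).
$$

\subsection{The Hodge filtration of a lattice}

Let $R$ be the completed local ring of $\CC$ at $\eta$. It is a discrete valuation ring with uniformiser $p$ and residue field $k(C)$. Let $t\in R^*$ lift a separating element of $k(C)$. Let $\partial:=t\,d/dt$ and let $\sigma:R\ra R$ be the lifting of the Frobenius such that $\sigma(t)=t^p$. If $M$ is a lattice, we write $M_R$ for its completed stalk at $\eta$, so that $(F^*M)_R=R\otimes_{\sigma,R}M_R$.

\begin{lemma}\label{descent}
Let $P\subseteq R\otimes_{\sigma,R}M_R$ be an $R$-submodule stable under $\partial$, and let $A:=\{m\in M_R\,|\,1\otimes m\in P\}$. Then $P=R\otimes_{\sigma,R}A$ and $p\,\partial A\subseteq A$.
\end{lemma}

\begin{proof}
We have
$$
R\otimes_{\sigma,R}M_R=\bigoplus_{a=0}^{p-1}t^a\otimes M_R,\qquad
\partial(t^a\otimes m)=t^a\otimes(a+p\,\partial)m.
$$
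As $n\ra\infty$, the operators $\partial^{(p-1)p^n}$ therefore converge $p$-adically to $0$ on the summand $a=0$ and to the identity on the others. Since $P$ is closed, it is stable under the projection onto the summand $a=0$. Let $v=\sum_a t^a\otimes m_a\in P$. Applying this projection to $t^{-a}v$, we see that $m_a\in A$ for every $a$. This proves the first assertion. The second one follows from $\partial(1\otimes m)=1\otimes p\,\partial m$.
\end{proof}

Suppose now that $M$ is stable under $\CO_E$. Let $H:=M/\varpi M$. This is a vector bundle with connection on $C$, since multiplication by $\varpi^{e-1}$ embeds it into $M/pM$. For $i\in\mZ$, we put
$$
L^i:=\varphi(M)\cap\varpi^iM,\qquad N^i:=L^i/\varpi L^{i-1},\qquad Z^i:=L^i/L^{i+1}.
$$
The sheaf $N^i$ is the image of $L^i$ in $\varphi(M)/\varpi\varphi(M)\simeq F^*H$. The sheaf $Z^i$ is the image of $L^i$ in $\varpi^iM/\varpi^{i+1}M\simeq H$, and it is horizontal.

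\begin{prop}\label{hodge}
There is a decreasing filtration of $H$ by $\CO_E$-stable subbundles $\Fil^i$ with the following properties.
\begin{itemize}
\item[\rm (a)] We have $N^i\subseteq F^*\Fil^i$, with equality at $\eta$. In particular $\deg(N^i)\leq p\deg(\Fil^i)$.
\item[\rm (b)] We have $\nabla(\Fil^i)\subseteq\Fil^{i-e}\otimes\Omega$.
\item[\rm (c)] We have $\deg(N^{i+1})=-\deg(Z^i)$ and $p\cdot h(M)=\sum_{i\in\mZ}\deg(N^i)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $A^i:=\{m\in M_R\,|\,\Phi(1\otimes m)\in\varpi^iM_R\}$. Let $\Fil^i$ be the subbundle of $H$ whose fibre at $\eta$ is the image of $A^i$. We apply Lemma \ref{descent} to $\Phi^{-1}(L^i_R)$. It shows that this module is $R\otimes_{\sigma,R}A^i$, whence (a). It also shows that $p\,\partial A^i\subseteq A^i$. Hence $\partial A^i\subseteq A^{i-e}$, which is (b).

If $L$ is a lattice stable under $\CO_E$ then $e\,[L:\varpi L]=[L:pL]=0$. Therefore
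$$
\deg(N^{i+1})=[L^{i+1}:\varpi L^i]=[L^{i+1}:L^i]=-\deg(Z^i).
$$
Now $L^i=\varphi(M)$ for $i\ll 0$ and $L^i=\varpi^iM$ for $i\gg 0$. So almost all these degrees vanish and their sum is $[M:\varphi(M)]$.
\end{proof}

For $E=\mQ_p$, the filtration and its transversality are due to Ogus \cite[Par. 2]{Ogus}.

\subsection{Semistable connections}

Let $H$ be a vector bundle of degree $0$ on $C$, with a connection $H\ra H\otimes\Omega$. We say that $H$ is {\it $\nabla$-semistable} if all its horizontal subsheaves have degree $\leq 0$. Notice that the saturation of a horizontal subsheaf is horizontal. The following estimate is well known (compare \cite{JP}).

\begin{lemma}\label{oper}
If $H$ is $\nabla$-semistable of rank $r$, then every subsheaf of rank $m$ of $H$ has degree at most $\frac12m(r-m)\chi$.
\end{lemma}

\begin{proof}
Let $\lambda_1\geq\dots\geq\lambda_r$ be the Harder-Narasimhan slopes of the vector bundle $H$, repeated according to the ranks. Suppose that $\lambda_j-\lambda_{j+1}>\chi$, and let $H_j$ be the step of rank $j$ of the Harder-Narasimhan filtration. The $\CO_C$-linear map $H_j\ra(H/H_j)\otimes\Omega$ induced by the connection vanishes for reasons of slopes. So $H_j$ is horizontal and of positive degree, which is excluded. Hence $\lambda_i-\lambda_j\leq(j-i)\chi$ for $i\leq j$. Since $\sum_i\lambda_i=0$, the degree of a subsheaf of rank $m$ is at most
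$$
\sum_{i\leq m}\lambda_i=\frac1r\sum_{i\leq m<j}(\lambda_i-\lambda_j)\leq\frac{\chi}{r}\sum_{i\leq m<j}(j-i)=\frac{m(r-m)}{2}\,\chi.\qedhere
$$
\end{proof}

The next two statements adapt the argument of Langton \cite{Langton}, which Langer \cite{Langer} extended to connections. We include the proofs, because the first one will be used a second time.

\begin{lemma}\label{chain}
Let $M_0\supseteq M_1\supseteq\cdots$ be lattices in $\CE$. Suppose that each $G_n:=M_n/M_{n+1}$ is a vector bundle on $C$, and that multiplication by $p$ induces isomorphisms $G_n\simeq G_{n+1}$. Then there is a horizontal subbundle $S\subseteq M_0$ such that $M_n=S+p^nM_0$ for all $n$. Furthermore $\deg(G_0)=0$.
\end{lemma}

\begin{proof}
The hypothesis implies that $M_i=p^iM_0+M_n$ for $i\leq n$. Let $Q_n:=M_0/M_n$. Then $Q_{n+1}/p^nQ_{n+1}=Q_n$, and for $i<n$ multiplication by $p^i$ identifies $G_0$ with $p^iQ_n/p^{i+1}Q_n=G_i$. Hence $Q_n$ is locally free over $\CO_\CC/p^n$. By the existence theorem, the $Q_n$ come from a locally free quotient $Q$ of $M_0$. Its kernel $S$ satisfies $M_n=S+p^nM_0$, and it is horizontal because the $M_n$ are. Finally, $\deg(G_0)$ is the degree of the generic fibre of $Q$, which is $0$ by Lemma \ref{basic} (a).
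\end{proof}

\begin{prop}[Langton, Langer]\label{langton}
There is a lattice $M\subseteq\CE$, stable under $\CO_E$, such that $M/pM$ is $\nabla$-semistable. This bundle remains $\nabla$-semistable over $\bar k$.
\end{prop}

\begin{proof}
For a lattice $M$, let $\delta(M)\geq 0$ be the largest degree of a horizontal subsheaf of $M/pM$. The horizontal subsheaves of degree $\delta(M)$ are subbundles, and they are closed under sums and intersections. Let $B(M)$ be the smallest one. Being unique, the subbundle defined in the same way over $\bar k$ descends to $k$; this proves the last assertion. For the same reason, if $M$ is stable under $\CO_E$ then $B(M)$ is stable under $\CO_E^*$, and hence under $\CO_E$.

Let $M_0$ be a lattice stable under $\CO_E$. One obtains such a lattice from an arbitrary one $M$ by intersecting the $a^{-1}M$, where $a$ runs through a $\mZ_p$-basis of $\CO_E$. Define inductively $B_n:=B(M_n)$, $G_n:=(M_n/pM_n)/B_n$ and $M_{n+1}:=\ker(M_n\ra G_n)$. The $M_n$ are lattices stable under $\CO_E$ and there are horizontal exact sequences
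$$
0\ra G_n\stackrel{p}{\longrightarrow}M_{n+1}/pM_{n+1}\ra B_n\ra 0.
$$
The horizontal subsheaves of $G_n$ have degree $\leq 0$. Hence $\delta(M_{n+1})\leq\delta(M_n)$. In case of equality, the image of $B_{n+1}$ in $B_n$ has degree $\delta(M_n)$ and is thus all of $B_n$. It follows that first $\delta(M_n)$ and then the rank of $B_n$ become constant. From that point on, $B_{n+1}\ra B_n$ is an isomorphism and so is $p:G_n\ra G_{n+1}$. Lemma \ref{chain} now gives $\delta(M_n)=-\deg(G_n)=0$.
\end{proof}

\section{The proof}

\subsection{The Arakelov inequality}

This subsection is devoted to Theorem \ref{main} (a). We start with the characterisation of minimal lattices.

\begin{prop}\label{minimal}
A lattice $M$ is minimal if and only if $M/pM$ is $\nabla$-semistable. In this case $h(M)\geq 0$.
\end{prop}

\begin{proof}
Suppose that $M/pM$ is $\nabla$-semistable and let $M'$ be any lattice. We claim that $[M:M']\geq 0$. Multiplying $M'$ by a power of $p$, we may assume that $M'\subseteq M$. Let $Q:=M/M'$. Each sheaf $p^iQ/p^{i+1}Q$ is the quotient of $M/pM$ by a horizontal subsheaf. Hence
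\begin{equation}\label{pos}
\deg(p^iQ/p^{i+1}Q)\geq 0
\end{equation}
for all $i$, and the claim follows. By Lemma \ref{basic} (b), $M$ is minimal. Taking $M'=\varphi(M)$, we find that $h(M)\geq 0$.

Conversely, suppose that $M/pM$ has a horizontal subbundle of positive degree. Its inverse image in $M$ is a lattice $M'$ with $[M:M']<0$, so that $h(M')<h(M)$.
\end{proof}

Let $M$ be the lattice given by Proposition \ref{langton}. It is minimal and $h(\CE)=h(M)\geq 0$. It remains to bound $h(M)$ from above, and for this we may suppose that $k$ is algebraically closed.

The action of the maximal unramified subring of $\CO_E$ decomposes $M$ into $f$ horizontal summands $M_\tau$, indexed by the embeddings $\tau$ of this subring into $W$. Their generic fibres are permuted cyclically by $\Phi$, so each of them has rank $er$. Let $H_\tau:=M_\tau/\varpi M_\tau$, so that $H=\bigoplus_\tau H_\tau$. The bundle $M_\tau/pM_\tau$ is a successive extension of $e$ copies of $H_\tau$. Hence $H_\tau$ has rank $r$ and $\sum_\tau\deg(H_\tau)=0$. Since $H_\tau$ embeds horizontally into $M/pM$, we conclude that it has degree $0$ and is $\nabla$-semistable.

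The filtration of Proposition \ref{hodge} is the direct sum of filtrations $\Fil^\bullet_\tau$ of the $H_\tau$. By parts (a) and (c) of that proposition, we have
\begin{equation}\label{sum}
h(M)\leq\sum_\tau\sum_{i\in\mZ}\deg(\Fil^i_\tau).
\end{equation}
Fix $\tau$. If $\Fil^i_\tau$ has rank $0$ or $r$, its degree is $0$. If $\Fil^{i-e}_\tau=\Fil^i_\tau$, then $\Fil^i_\tau$ is horizontal by Proposition \ref{hodge} (b), and its degree is $\leq 0$. For each $m$ with $0<m<r$, there are at most $e$ indices $i$ such that $\Fil^i_\tau$ has rank $m$ and differs from $\Fil^{i-e}_\tau$. Lemma \ref{oper} therefore gives
$$
\sum_{i\in\mZ}\deg(\Fil^i_\tau)\leq e\sum_{m=1}^{r-1}\frac{m(r-m)}{2}\,\chi=e\cdot\frac{r^3-r}{12}\cdot\chi.
$$
There are $f$ embeddings $\tau$ and $ef=[E:\mQ_p]$. In view of (\ref{sum}), Theorem \ref{main} (a) is proved.

\begin{remark}
Suppose that $E=\mQ_p$ and let $h^i$ be the rank of $\Fil^i/\Fil^{i+1}$ for a minimal lattice. The same argument gives
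$$
h(\CE)\leq\frac{\chi}{2}\sum_{i<j}(j-i)\,h^ih^j.
$$
For $h^0=h^1=a$ the right-hand side is $a^2\chi/2$, whereas Theorem \ref{FD} has $a\chi/2$. So the method gives the best constant for a given rank, but it does not recover the complex constant for given Hodge numbers.
\end{remark}

\begin{remark}
Lattices with semistable reduction were used in the study of isocrystals by Esnault and Shiho \cite{ES}. The idea of obtaining a good object by minimising a height in an isogeny class goes back, for abelian varieties, to Faltings; compare also \cite{Yuan}.
\end{remark}

\subsection{Sharpness}

We now turn to Theorem \ref{main} (b). Let $k=\overline{\mF}_p$. Let $\CC$ be a connected component of the compactified modular curve over $W$ of some full level $\geq 3$ prime to $p$, and let $\CD$ be the divisor of cusps. Let $M_1$ be the logarithmic de Rham cohomology in degree $1$ of the universal generalised elliptic curve. We recall three facts from \cite[Appendices 1 and 2]{Katz-modular}.
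\begin{itemize}
\item There is an exact sequence $0\ra\omega\ra M_1\ra\omega^{\vee}\ra 0$, and $\deg(\omega)>0$.
\item The Kodaira-Spencer map $\omega\ra\omega^\vee\otimes\Omega_{\CC/W}(\log\CD)$ is an isomorphism. In particular $\chi=2\deg(\omega)$.
\item $M_1$ is a lattice in an $F$-isocrystal. If $x,y$ is a local basis of $M_1$ such that $y$ generates $\omega$, then $\Phi(1\otimes x)$ and $p^{-1}\Phi(1\otimes y)$ form a local basis of $M_1$.
\end{itemize}
Let $M:=\Sym^{r-1}(M_1)$ and $H:=M/pM$. By the third fact, the filtration $\Fil^\bullet$ of $H$ is the one induced by $\omega$, and $N^i=F^*\Fil^i$ for all $i$. The graded pieces are $\gr^j\simeq\omega^{\otimes(2j-r+1)}$ for $0\leq j\leq r-1$. Proposition \ref{hodge} (c) gives
$$
h(M)=\sum_{j=0}^{r-1}j\,(2j-r+1)\deg(\omega)=\frac{r^3-r}{6}\deg(\omega)=\frac{r^3-r}{12}\,\chi.
$$

We have to check that $M$ is minimal. For $1\leq j\leq r-1$, the connection induces $j$ times the Kodaira-Spencer map from $\gr^j$ to $\gr^{j-1}\otimes\Omega$. This is an isomorphism, because $j<r\leq p$. Let $B\subseteq H$ be a horizontal subsheaf of rank $m$, with the induced filtration. If $\gr^j(B)\neq 0$ and $j\geq 1$, it follows that $\gr^{j-1}(B)\neq 0$. So $\gr^j(B)\neq 0$ exactly when $0\leq j<m$, and
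$$
\deg(B)\leq\sum_{j=0}^{m-1}(2j-r+1)\deg(\omega)=-m(r-m)\deg(\omega)\leq 0.
$$
Thus $M$ is minimal by Proposition \ref{minimal}, which settles the case $E=\mQ_p$.

For general $E$, consider $M\otimes_{\mZ_p}\CO_E$. It is a direct sum of $[E:\mQ_p]$ copies of $M$. Its reduction is therefore $\nabla$-semistable and its height is $[E:\mQ_p]\cdot h(M)$. This completes the proof of Theorem \ref{main}.

\subsection{Irreducible $F$-isocrystals}

In this subsection and in the next one, $E=\mQ_p$ and $\varpi=p$.

\begin{proof}[Proof of Theorem \ref{irr} {\rm (a)}]
Call a minimal lattice {\it optimal} if $\sum_j\mu_j^2$ is as small as possible among minimal lattices. Let $M$ be optimal and suppose that $\mu_{m+1}-\mu_m\geq 2$ for some $m$. We shall show that $\CE$ is reducible.

The sum $\sum_j\mu_j$ is the same for all lattices. Multiplying $\Phi$ by a power of $p$ shifts all the Hodge slopes by one integer, so it does not change the optimal lattices. We may thus assume that $\mu_m<0<\mu_{m+1}$.

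We apply Lemma \ref{descent} to $p^n\Phi^{-1}(M_R)$ for some large $n$, and we choose a basis $e_1,\dots,e_r$ of $M_R$ adapted to the resulting submodule. Then
$$
\Phi(1\otimes e_j)=p^{\mu_j}f_j,
$$
where $f_1,\dots,f_r$ is another basis of $M_R$. At $\eta$, the sheaf $\Fil^i$ is spanned by the $e_j$ with $\mu_j\geq i$, and $Z^i$ is spanned by the $f_j$ with $\mu_j\leq i$.

Let $V:=\Fil^0=\Fil^1$ and $Z:=Z^0$. These are horizontal subsheaves of $H=M/pM$, of ranks $r-m$ and $m$; for $V$, this follows from Proposition \ref{hodge} (b). Since $H$ is $\nabla$-semistable, Proposition \ref{hodge} gives
$$
0\geq\deg(Z)=-\deg(N^1)\geq-p\deg(V)\geq 0.
$$
So $V$ and $Z$ have degree $0$, and $Z$ is a subbundle. Let $M':=\ker(M\ra H/V)$. We have $[M:M']=0$, so $M'$ is minimal. We claim that
\begin{itemize}
\item[(i)] $M'$ has the same Hodge slopes as $M$ and is thus optimal;
\item[(ii)] $H=Z\oplus V$;
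\item[(iii)] the subbundle $Z'\subseteq M'/pM'$ attached to $M'$ is $pM/pM'$.
\end{itemize}

The module $M'_R$ has the basis $pe_1,\dots,pe_m,e_{m+1},\dots,e_r$. Hence $\varphi(M')_R$ has the basis
$$
p^{\mu_1+1}f_1,\ \dots,\ p^{\mu_m+1}f_m,\ p^{\mu_{m+1}}f_{m+1},\ \dots,\ p^{\mu_r}f_r,
$$
in which the exponents are still in increasing order. Put $s_l:=\mu_1+\dots+\mu_l$, and define $s'_l$ similarly from the Hodge slopes $\mu'_j$ of $M'$. Then $s'_l$ is the largest integer $v$ such that $\Lambda^l\varphi(M')_R\subseteq p^v\Lambda^lM'_R$. We have
$$
\Lambda^l\varphi(M')_R\ \subseteq\ p^{s_l+\min(l,m)}\Lambda^lM_R\ \subseteq\ p^{s_l}\Lambda^lM'_R.
$$
So $s'_l\geq s_l$ for all $l$, with equality for $l=r$. By the strict convexity of the square, it follows that $\sum_j(\mu'_j)^2\leq\sum_j\mu_j^2$, with equality only if $\mu'_j=\mu_j$ for all $j$. Since $M$ is optimal, this proves (i).

In particular $s'_m=s_m$. Because $\mu_{m+1}\geq\mu_m+2$, the module $\Lambda^m\varphi(M')_R$ is generated by $p^{s_m+m}f_1\wedge\dots\wedge f_m$ and by elements of $p^{s_m+m+1}\Lambda^mM_R\subseteq p^{s_m+1}\Lambda^mM'_R$. Therefore
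$$
p^mf_1\wedge\dots\wedge f_m\notin p\,\Lambda^mM'_R.
$$
This means that the coefficient of $e_1\wedge\dots\wedge e_m$ in $f_1\wedge\dots\wedge f_m$ is a unit. In other words, the map $Z\ra H/V$ is an isomorphism at $\eta$. Both sides are vector bundles of degree $0$, so it is an isomorphism everywhere. This proves (ii).

For $j\leq m$ we have $\mu_j<0$, so $pf_j$ lies in $\varphi(M')_R\cap M'_R$ and its class lies in $Z'$. By (ii), these classes span $pM/pM'\simeq H/V$ at $\eta$. By (i), $Z'$ is a subbundle of rank $m$. This proves (iii).

By (i), we may repeat the construction indefinitely. We obtain optimal lattices $M=M_0\supseteq M_1\supseteq\cdots$ with the same Hodge slopes, such that $M_n/M_{n+1}=(M_n/pM_n)/V_n$. By (iii) for $M_n$ and (ii) for $M_{n+1}$, we have
$$
M_{n+1}/pM_{n+1}=(pM_n/pM_{n+1})\oplus V_{n+1}.
$$
So multiplication by $p$ is an isomorphism from $M_n/M_{n+1}$ to $M_{n+1}/M_{n+2}$. Lemma \ref{chain} provides a horizontal subbundle $S\subseteq M$ of rank $r-m$, such that $M_n=S+p^nM$. For every $n$, we have
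$$
p^{-\mu_1}\Phi(F^*S)\subseteq p^{-\mu_1}\varphi(M_n)\subseteq M_n=S+p^nM.
$$
Hence the generic fibre of $S$ is stable under $\Phi$. This contradicts the irreducibility of $\CE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irr} {\rm (b)}]
Fix a minimal lattice $M_0$. Enlarging $c$, we may assume that it is an integer and that $p^c\varphi(M_0)\subseteq M_0$. Let $\Sigma$ be the set of lattices $M$ as in the statement, normalised by $M\subseteq M_0$ and $M\not\subseteq pM_0$. For $M\in\Sigma$, Lemma \ref{basic} (b) gives $[M_0:M]\leq 2c$.

Put $M_{(n)}:=M+p^nM_0$. By (\ref{pos}), the sheaves $M_{(n)}/M_{(n+1)}$ have non-negative degrees. These degrees add up to $[M_0:M]$, so they lie between $0$ and $2c$. Now $M_{(n)}/M_{(n+1)}$ is a quotient of the coherent sheaf $M_{(n)}/pM_{(n)}$ on $C$. Since $k$ is finite and Quot schemes are of finite type, there are only finitely many possibilities for $M_{(n+1)}$ once $M_{(n)}$ is given.

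Suppose that $\Sigma$ is infinite. We can then find subsheaves $K_n\subseteq M_0$, with $K_n=K_{n+1}+p^nM_0$, such that each $K_n$ is equal to $M_{(n)}$ for infinitely many $M\in\Sigma$. By the existence theorem, there is a coherent subsheaf $S\subseteq M_0$ such that $K_n=S+p^nM_0$ for all $n$. It is horizontal and stable under $p^c\Phi$, because the $K_n$ are. It is not $0$, because $K_1\neq pM_0$. Since $\CE$ is irreducible, $S$ has rank $r$. So $S$ contains $p^nM_0$ at $\eta$, for some $n$.

Let $M\in\Sigma$ be such that $M_{(n+1)}=K_{n+1}$. By Nakayama's lemma, $M$ contains $p^nM_0$ at $\eta$, and hence everywhere. Thus $M=K_{n+1}$. This contradicts the fact that there are infinitely many such $M$.
\end{proof}

\begin{remark}
The extraction of a subobject from infinitely many lattices follows the pattern of Tate's proof of the isogeny theorem \cite{Tate}.
\end{remark}

\subsection{Newton polygons}

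We finally prove Corollary \ref{jumps}. Let $x\in C(k)$, and let $t$ be a coordinate on $\CC$ at $x$, which defines $\CD$ if $x\in D$. The lifting $t\mapsto t^p$ preserves the section $t=0$. So if $M$ is a lattice with $\varphi(M)\subseteq M$, then $M_x:=M/tM$ is an $F$-crystal over $k$. The Newton polygon of $\CE$ at $x$ is by definition that of $M_x$, and we write $\nu_x(m)$ for the sum of its $m$ smallest slopes.

We shall use the basic slope estimate of Katz \cite[1.4]{Katz-slope}. It says the following. Consider an $F$-crystal of rank $b$ over $k$, with least Newton slope $\lambda$. If $p^{v}$ is the largest power of $p$ dividing the $n$-th iterate of its Frobenius, then
\begin{equation}\label{katz}
(n-b+1)\lambda\leq v\leq n\lambda.
\end{equation}

The Newton polygon of $\CE$ is determined by those of its irreducible constituents, and the function $r^3-r$ is superadditive. So we may assume that $\CE$ is irreducible. Let $M$ be as in Theorem \ref{irr} (a). Multiplying $\Phi$ by a power of $p$, we may assume that $\mu_1=0$, and then
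$$
p^{r-1}M\subseteq\varphi(M)\subseteq M.
$$
In particular $\nu_x(m)<r^2$ for all $x$ and $m$. Let $n=2^rr^4$ and $Q:=M/\varphi^n(M)$. We have
$$
\deg(Q)=(p+p^2+\dots+p^n)\,h(M)\leq 2p^nh(\CE).
$$
Each sheaf $T_i:=p^iQ/p^{i+1}Q$ is the quotient of $M/pM$ by a horizontal subsheaf, and so is the quotient of $T_i$ by its torsion. The latter has degree $\geq 0$, so the torsion of $T_i$ has length at most $\deg(T_i)$. Hence all the $T_i$ are locally free outside a set $J\subseteq C(k)$ such that
$$
\#J\leq 2p^nh(\CE)\leq\frac{r^3-r}{6}\,p^n\chi.
$$

Let $x\notin J$. Then $t$ is not a zero divisor on the sheaves $Q/p^iQ$ at $x$, so the length of $Q/(p^i,t)Q$ is the length of $Q/p^iQ$ at $\eta$. These lengths determine the elementary divisors of $\Phi^n$ on $M_x$, which are therefore independent of $x$. In particular, the largest power $p^{v(m)}$ dividing $\Phi^n$ on $\Lambda^mM_x$ is independent of $x$. The rank of $\Lambda^mM_x$ is at most $2^r$, so (\ref{katz}) gives
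$$
0\leq\nu_x(m)-\frac{v(m)}{n}<\frac{2^rr^2}{n}=\frac1{r^2}.
$$
The numbers $\nu_x(m)$ are rational with denominators at most $r$, and two distinct such numbers differ by at least $1/r^2$. So $\nu_x(m)$ does not depend on $x\notin J$, which proves the corollary.

\end{document}
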